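# Quantized Fourier–Mukai kernels and Hodge isometries of singular symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rational Hodge isometries between deformation equivalent projective $\mathbb Q$-factorial terminal primitive symplectic varieties with $b_2\geq5$ are algebraic, under an orientation condition that is needed only when $b_2$ is odd and the Picard number is one. We deduce the Lefschetz standard conjecture in degree two for resolutions of primitive symplectic varieties with $b_2\ge5$ and arbitrary singularities, and for the varieties of numerical Kodaira dimension zero whose symplectic factors are of this kind.

## 1. Introduction

A Fourier–Mukai equivalence can exchange commutative and noncommutative deformations ([To], [BBP], [ABP]). Kashiwara and Schapira [KS] built a calculus of kernels for the resulting DQ-modules. Petit [Pe] showed that, on smooth projective varieties, invertibility of a coherent DQ-kernel can be read off modulo $\hbar$. Here we use such kernels to produce algebraic cycles.

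The Hodge conjecture predicts that a rational Hodge isometry between the second cohomology groups of two symplectic varieties is induced by a cycle of codimension two. For the identity, this is the Lefschetz standard conjecture in degree two. The prediction is known for K3 surfaces ([Bu], [Hu]) and for manifolds of $K3^{[n]}$ type [Ma]. The Lefschetz conjecture is known for the types $K3^{[n]}$ [CM], generalized Kummer ([Fo], [DWZ]) and OG10 [HS], and in degree two in the presence of a Lagrangian fibration [V]. In dimension greater than two, the results on whole deformation classes move a stable sheaf along twistor lines. To our knowledge this tool is unavailable beyond quotient singularities, whereas the symplectic factors of minimal models with trivial canonical class [HP] can be much more singular.

Our main result, Theorem 4.4, proves the prediction for every deformation class of $\mathbb Q$-factorial terminal primitive symplectic varieties with $b_2\geq5$, under the orientation condition mentioned in the abstract. Corollary 4.5 gives the consequences for the Lefschetz conjecture, with no restriction on the singularities.

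We start from a variety with two transverse Lagrangian fibrations and convolve their relative Fourier–Mukai kernels. Convolutions of this kind appear in the smooth setting in [HS]. We construct our kernels only outside codimension two, where the singularities are invisible. Quantizing the variety in the middle of the convolution then deforms the two outer varieties commutatively, in an arbitrary direction. These deformations are a priori defined only outside codimension two, and the main point is to extend them (Theorem 3.6). Sections of DQ-modules provide a map to a moduli space of quiver representations, and an extension theorem for pluricanonical forms does the rest.

One input, Theorem 2.2(ii), comes from a recent preprint [O]. It is used only to obtain the two fibrations. For smooth varieties it is also proved in [EM].

Section 2 collects the facts we need on symplectic varieties. Section 3 constructs, quantizes and algebraizes the kernels. Section 4 proves the main theorem. The appendix proves the extension theorem for formal deformations.

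## 2. Some recollections on symplectic varieties

We work over $\mathbb C$, and cycles have rational coefficients. A Zariski open subset is *large* if its complement has codimension at least two. We set $R=\mathbb C[[\hbar]]$.

### 2.1. Primitive symplectic varieties

A *primitive symplectic variety* is a normal compact Kähler variety $X$ with rational singularities such that $H^1(X,\mathcal O_X)=0$ and $H^0(X_{\rm reg},\Omega^2)$ is spanned by a symplectic form $\sigma$. We call it *minimal* if it is $\mathbb Q$-factorial and terminal. Every projective one has a minimal crepant model [BCHM], whose $b_2$ is at least as large. We write $\tilde X$ for a resolution.

**Theorem 2.1** ([N], [BL]). *Let $X$ be projective and minimal, of dimension $2n$.*

1. *The Hodge structure $H^2(X,\mathbb Q)$ is pure. It carries an integral form $q$ of signature $(3,b_2-3)$ satisfying the Fujiki relation $\int x^{2n}=c_Xq(x)^n$. The exceptional divisors span a complement to it in $H^2(\tilde X,\mathbb Q)$.*
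2. *The singular locus has codimension at least four, and all deformations are locally trivial. The space $\operatorname{Def}(X)$ is smooth, its family has a simultaneous resolution, and its period map is a local isomorphism. Thus $H^1(X,T_X)$ is the space of skew endomorphisms of $H^2(X,\mathbb C)$ of type $(-1,1)$.*
3. *Assume $b_2\geq5$, and let $\mathfrak M$ be the component of the marked moduli space containing $X$. Its members are minimal, and they are projective as soon as they have a rational $(1,1)$-class of positive square. The period map $\mathfrak M\to\Omega$ is surjective, and it is injective over very general points.*

We fix such a component $\mathfrak M$, with lattice $\Lambda$ of rank at least $5$.

### 2.2. Lagrangian fibrations

**Theorem 2.2.** *Let $X$ be a projective member of $\mathfrak M$.*

(i) ([LMP, §7, Prop. 7.7]) *There is a constant $C$, depending only on $\mathfrak M$, such that the ample cone of $X$ equals its positive cone whenever $NS(X)$ has no integral class $z$ with $-C\le q(z)<0$.*

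(ii) ([O], applied with $K_X\sim0$) *Every nef divisor on $X$ is numerically equivalent to a semiample $\mathbb Q$-divisor.*

(iii) ([S], [Mat, Thm. 3.1]) *Let $f:X\to B$ be a fibration with $0<\dim B<2n$. Then all fibres have dimension $n$, the class of $\sigma$ vanishes on every fibre, and the general fibre is an abelian variety. Moreover $f(X_{\rm sing})$ has codimension at least two.*

**Definition 2.3.** A plane $N\subset\Lambda_{\mathbb Q}$ is *split* if it is nondegenerate and contains an isotropic line. It is *wall-free* if moreover no $z\in N\cap\Lambda$ satisfies $-C\le q(z)<0$. A *boost* of a split plane $N$ is an isometry that is trivial on $N^\perp$ and multiplies the two isotropic lines by $t$ and $t^{-1}$, with $t\in\mathbb Q_{>0}$.

### 2.3. Algebraic isometries

Let $X,X'$ be projective and minimal. Through $q$, a Hodge isometry $\psi:H^2(X,\mathbb Q)\to H^2(X',\mathbb Q)$ defines a class in $H^2(X)\otimes H^2(X')\subset H^4(\tilde X\times\tilde X')$. We say that $\psi$ is *algebraic* if this is the class of a cycle.

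This property depends only on the restriction of $\pm\psi$ to $T(X)=NS(X)^\perp$. It is stable under inverses. It is also stable under composition, since for $L$ ample the form $\int xyL^{2n-2}$ is a nonzero multiple of $q$ on $T(X)$.

Let $h\in\Lambda_{\mathbb Q}$ be *positive*, that is $q(h)>0$, and set $\Omega_h=\Omega\cap h^\perp$. We say that $g\in O(\Lambda_{\mathbb Q})$ is algebraic at $p\in\Omega_h$ if it induces an algebraic isometry between members of $\mathfrak M$ with periods $p$ and $gp$. We say that $g$ is *algebraic along $h$* if this holds for all $p\in\Omega_h$.

**Lemma 2.4.** *Algebraicity at $p$ does not depend on the chosen members of $\mathfrak M$. If it holds on a nonempty open subset of a component of $\Omega_h$, it holds on that component.*

*Proof.* In a family of compact Kähler manifolds over a small ball, the relative cycle space has countably many components, each proper over the ball. By Baire's theorem, a flat class represented by a cycle on a nonmeagre set of fibres is represented by a cycle on all fibres. This proves the second assertion, given the first.

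Two Kuranishi families with the same periods have isomorphic very general marked fibres. By the same argument, the graphs of these isomorphisms specialize to a cycle inducing the identity of $\Lambda$ on any given pair of fibres. Composing with this cycle proves the first assertion. ∎

## 3. Lagrangian kernels in the quantized setting

In this section $N$ is a wall-free plane, and $X\in\mathfrak M$ has a very general period in $N^\perp$. Then $NS(X)_{\mathbb Q}=N$. Since $\dim N^\perp\ge3$, the only Hodge endomorphisms of $T(X)$ are scalars.

By Theorem 2.2, the two isotropic rays of the nef cone, spanned by classes $\ell_1$ and $\ell_2$, define fibrations $f_i:X\to B_i$. The map $(f_1,f_2)$ is finite, and every big divisor on $X$ is ample. We fix an ample line bundle $L$ and set $U=X_{\rm reg}$.

### 3.1. A kernel in codimension one

Let $f:X\to B$ be either fibration. Over a dense open subset $B'$, it is a torsor under an abelian scheme $A$ with polarization $\phi_L:A\to\hat A$. For every positive multiple $k$ of a suitable integer, there is a relatively ample line bundle $M$ on $\hat A$ with $\phi_M\phi_L=k$.

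Let $V$ be the dual of the Fourier transform of $M$. On each fibre, $V$ is a stable semihomogeneous bundle [Mu], and
$$\chi(V)=1,\qquad t_{ka}^*V\simeq V\otimes\phi_L(a),\qquad \operatorname{ch}V=\operatorname{rk}(V)\,e^{c_1(L)/k}.\tag{3.1}$$
Distinct translates of $V$ are orthogonal.

Let $d(x,y)=x-y$. Then $d^*V$ is a family of $L$-stable sheaves on $X$, parametrized by $y\in f^{-1}(B')$. Since $\chi=1$, their Simpson moduli space is fine and projective [HL]. Let $Y$ be the reduced closure of this family, and let $K$ be the universal sheaf. Each $K_y$ is simple, hence is a sheaf on a scheme-theoretic fibre $X_b$. This gives a morphism $Y\to B$.

The next lemma adapts a support estimate of Arinkin [A].

**Lemma 3.1.** *Let $b$ be a general point of a divisor of $B$, and let $y\in Y_b$. Then*
$$\Sigma_y=\{y'\in Y_b:\operatorname{Ext}_X^*(K_y,K_{y'})\ne0\}$$
*has dimension at most one.*

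*Proof.* The variety $X$ is smooth along $X_b$, and $\dim Y_b\le n$.

(a) Let $O$ be a coordinate ball around $b$. The Hamiltonian flows of the coordinates define an action $\tau$ of $\mathbb C^n$ on $f^{-1}(O)$, by translations on the smooth fibres. Set $P_g=\tau_g^*L\otimes L^{-1}$.

The sheaf $R^1f_*\mathcal O_X$ is torsion free by Kollár's theorem, so $\tau$ acts trivially on it. Hence $\tau_{g'}^*P_g\simeq P_g$ and $P_{g+g'}\simeq P_g\otimes P_{g'}$. By (3.1), the stable families $\tau_{kg}^*K$ and $K\otimes P_g$ have the same classifying map over $B'$, and so over all of $O$. Thus
$$\tau_{kg}^*K\simeq K\otimes P_g\otimes N_g,\tag{3.2}$$
where $N_g$ is a holomorphic family of line bundles on $Y|_O$ with $N_0$ trivial.

(b) Let $G$ be the Zariski closure of $\tau(\mathbb C^n)$ in $\operatorname{Aut}^0(X_b)$. It is commutative and acts on $Y_b$. By generic smoothness, $df$ has rank at least $n-1$ at every point of $X_b$. So the $\tau$-orbits in $X_b$ have dimension at least $n-1$.

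The same holds in $Y_b$. Indeed, suppose that the line $\mathbb Cg$ fixes $y'$. Choose a closed $G$-orbit $Z$ in the support of $K_{y'}$; it is an abelian variety. Restricting (3.2) to $Z$ and taking determinants shows that $P_{tg}|_Z$ is torsion for all $t$. Since $L|_Z$ is ample, $\mathbb Cg$ acts trivially on $Z$. Such $g$ form a space of dimension at most one.

(c) Let $\Gamma$ be a smooth projective curve mapping to $\Sigma_y$. Some relative Ext sheaf from $K_y$ to $K_\Gamma$ has positive rank on $\Gamma$. By (3.2), it is unchanged by tensoring with $N_g$. So $N_g|_\Gamma$ is torsion for all $g$, and is trivial by continuity.

Set $\lambda_m(g)=\det Rp_{\Gamma*}(K_\Gamma\otimes L^m\otimes P_g)$ for $m\geq0$. Pulling back by $\tau_{kg}$ gives $\lambda_m(0)\simeq\lambda_m((1+mk)g)$, so $\lambda_m$ is constant. The moduli space has an ample line bundle $\lambda$ that is a product of powers of the determinants $\det Rp_*(K\otimes L^m)$. By (3.2) again, $g^*\lambda\otimes\lambda^{-1}$ is trivial on $\Gamma$ for all $g\in G$.

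(d) Let $Y'$ be the normalization of a component of $Y_b$. The bundles $g^*\lambda\otimes\lambda^{-1}$ form an abelian subvariety of $\operatorname{Pic}^0(Y')$. Let $\alpha$ be the induced morphism from $Y'$ to the dual abelian variety. It is $G$-equivariant. By (c), it contracts every component of the preimage of $\Sigma_y$.

Since $\lambda$ is ample, $\alpha$ is finite on a closed orbit. By (b), $G$ therefore translates the target in at least $n-1$ independent directions. So all fibres of $\alpha$ have dimension at most one. ∎

**Proposition 3.2.** *There is a large open subset $B^\circ\subset B_{\rm reg}$, with $X^\circ=f^{-1}(B^\circ)\subset U$, such that $Y|_{B^\circ}\simeq X^\circ$ and $K$ induces an autoequivalence of $D^b_{\rm coh}(X^\circ)$.*

*Proof.* By Lemma 3.1, over a large open subset $B^\circ$ the pairs $(y,y')$ with $\operatorname{Ext}^*(K_y,K_{y'})\neq0$ form a set of dimension at most $2n$. We apply the argument of [BM, §6] and [BKR, §§5–6], which is local on $B$.

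Off the diagonal, the relative Ext complex has amplitude $[1,2n-1]$, by stability and Serre duality. By the intersection theorem, its support there has dimension at least $2n+2$, and so is empty. The same theorem shows that $Y^\circ=Y|_{B^\circ}$ is smooth. Since $\omega_X$ is trivial, $K$ induces an equivalence $D^b_{\rm coh}(Y^\circ)\simeq D^b_{\rm coh}(X^\circ)$, and $\omega_{Y^\circ}$ is trivial.

Hence the birational map $Y^\circ\dashrightarrow X^\circ$ is an isomorphism in codimension one. The transform of $\lambda$ is ample on the general fibre. Since $X$ is $\mathbb Q$-factorial of Picard number two, this transform is $f$-ample. The map is therefore an isomorphism. ∎

### 3.2. Convolution of the two kernels

Choose integers $k_1,k_2$ as above. We obtain kernels $K_i$ on $U\times X_i^\circ$. Replace them by $K_i\otimes L^m$ with $m\gg0$, the twist being on the factor $U$. Write $e(\cdot)$ for the multiplicity of a sheaf. By boundedness and [HL, Thm. 4.4.1], we may assume the following for all $y$.

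- **(P1)** The sheaf $K_{i,y}$ is globally generated and has no higher cohomology.
- **(P2)** If $K'\subset K_{i,y}$ and $0<e(K')<e(K_{i,y})$, then $h^0(K')/e(K')<h^0(K_{i,y})/e(K_{i,y})$.
- **(P3)** The space $H^0(K_{i,y})$ surjects onto the restriction of $K_{i,y}$ to the union of any two fibres of the other fibration.

Let $E=Rp_*(K_1\otimes^LK_2)$ be the convolution over $U$. It is a perfect complex on $X_1^\circ\times X_2^\circ$.

The sheaf $K_i$ is flat over $X_i^\circ$, with pure fibres and Cohen–Macaulay generic fibre. It is therefore $S_2$, hence Cohen–Macaulay outside codimension three in its support. The two supports meet properly, in a scheme that is flat over each of them and finite over $X_1^\circ\times X_2^\circ$. Thus $E$ is a vector bundle, of some rank $r>0$, on an open subset $\Theta$ whose complement in $X_1^\circ\times X_2^\circ$ has codimension at least three.

Extend $\mathcal End(E)|_\Theta$ to a coherent sheaf on $\tilde X\times\tilde X$. Take the $(2,2)$ Künneth component of its $\operatorname{ch}_2$, modulo exceptional classes. This gives a Hodge class
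$$\delta\in H^2(X,\mathbb Q)\otimes H^2(X,\mathbb Q).$$
It is independent of the extension, since cycles of codimension two supported off $\Theta$ contribute only terms with an exceptional factor.

**Lemma 3.3.** *The class $\delta$ is nonzero.*

*Proof.* Let $\Gamma\subset X_1^\circ$ be a general complete intersection curve, and let $F$ be a general fibre of $f_2$. The leading term of $\operatorname{ch}(K_1|_{F\times\Gamma})$ is an effective $1$-cycle $D$, of degree $a>0$ over $\Gamma$. Its image in $F$ is nonzero.

By (3.1), on $F\times F$ we have $\operatorname{ch}K_2=r_2\exp(x\otimes1+\pi+1\otimes x')$, where $\pi\in H^1(F)\otimes H^1(F)$ is nondegenerate. The class $c_1(E)$ has no component in $H^1(\Gamma)\otimes H^1(F)$, because $H^1(\tilde X)=0$. Riemann–Roch therefore gives
$$\operatorname{ch}E|_{\Gamma\times F}=r_2e^{x'}\Big(a+a'\,\mathrm{pt}\otimes1+\tfrac12\,\mathrm{pt}\otimes\textstyle\int_D\pi^2\Big)$$
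for some $a'\in\mathbb Q$. Hence $\delta|_{\Gamma\times F}=r_2^2a\,\mathrm{pt}\otimes\int_D\pi^2$. This is nonzero, since $\pi^2$ induces an isomorphism $H_2(F)\to H^2(F)$. ∎

### 3.3. Quantization

We now use the analytic topology. Set $\mathsf V=H^1(X,T_X)\oplus\mathbb C\oplus\mathbb C$, with coordinates $(s,\nu,c)$, and identify $\operatorname{Def}(X)$ with a germ in the first summand.

The smooth locus of the Kuranishi family carries a relative symplectic form $\sigma_s$. By [Y], the Poisson deformation of $\mathcal O_U$ with bracket $\nu\sigma_s^{-1}$ has a quantization, which is an algebroid over $\mathbb C[[s,\nu]]$. We twist it by the flat gerbe $\exp(c\bar\sigma)$, where $\bar\sigma\in H^2(X,\mathbb C)$.

Every $v\in\hbar\mathsf V[[\hbar]]$ then gives a DQ-algebroid $\mathcal A_v$ on $U$. Adding $\hbar^jw$ to $v$ changes $\mathcal A_v$ modulo $\hbar^{j+1}$ by a class $\mu(w)\in HH^2(U)$. The bivector part of $\mu(s,\nu,c)$ is a fixed nonzero multiple of $\nu\sigma^{-1}$, and $\mu(s,0,c)=s+c\bar\sigma$.

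**Definition 3.4.** An *$i$-th dual* of $\mathcal A_v$ consists of:

- a formal deformation $\mathfrak U_i$ of $X_i^\circ$ over $R$;
- a gerbe on $\mathfrak U_i$, trivialized modulo $\hbar$;
- a twisted coherent kernel $\mathcal K_i$ on $U\times\mathfrak U_i$, flat over $R$, with $\operatorname{gr}_\hbar\mathcal K_i=K_i$.

We require $\mathcal K_1$ to be a left $\mathcal A_v$-module and $\mathcal K_2$ a right one. Duals modulo $\hbar^j$ are defined in the same way. We call $v$ *dualizable* if both duals exist.

If $v$ is dualizable, the convolution $\mathcal E$ of $\mathcal K_2$ and $\mathcal K_1$ over $\mathcal A_v$ is coherent, and $\operatorname{gr}_\hbar\mathcal E=E$ [KS, Prop. 3.1.4, Thm. 3.2.1]. It is therefore a twisted vector bundle over $\Theta$, where $\mathcal End(\mathcal E)$ is an ordinary vector bundle.

The next lemma is an instance of the transport of deformations in [To] and [ABP].

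**Lemma 3.5.**

(i) *An $i$-th dual is unique, also locally on $B_i^\circ$, and its existence is a local question on $B_i^\circ$.*

(ii) *There is a subspace $\mathsf W\subset\mathsf V$ of codimension two with the following property. If both duals exist modulo $\hbar^j$, the values of the $j$-th coefficient of $v$ for which they exist modulo $\hbar^{j+1}$ form a coset of $\mathsf W$.*

(iii) *Changing that coefficient by $w\in\mathsf W$ changes $\mathfrak U_i$ by $\xi_i(w)$, where $\xi_i:\mathsf W\to H^1(X_i^\circ,T)$ is linear and injective.*

*Proof.* (i) Since $K_i$ is invertible, the Hochschild cohomology of either copy of $X_i^\circ$ maps isomorphically to $\operatorname{Ext}^*(K_i,K_i)$. In particular, the relative Ext sheaves on the parameter space are the $\wedge^aT$.

Suppose that a dual is given modulo $\hbar^j$, and lift $\mathfrak U_i$ locally. The obstruction to lifting $\mathcal K_i$ is a section of $\wedge^2T$ that does not depend on this choice. If it vanishes, the local lifts form a torsor under $T$, on which the infinitesimal automorphisms of the lifted base act simply transitively. The automorphisms of a lift are functions. Hence the local lifts glue uniquely to a deformation, a gerbe and a twisted kernel.

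(ii) The obstruction lies in $H^0(X_i^\circ,\wedge^2T)=\mathbb C\sigma^{-1}$. Adding $\hbar^jw$ changes it by $\pi_i(w)$, for a linear form $\pi_i$ independent of $j$.

If $\pi_i(s,0,0)=0$, a general $K_{i,y}$ deforms along $s$. Then $s$ annihilates the class of its support $F$. Pairing with $\sigma L^{n-1}$ gives $\int_Fs(\sigma)L^{n-1}=0$. By the Fujiki relation, this means $q(s(\sigma),\ell_i)=0$. These two conditions are independent, so $\mathsf W=\ker\pi_1\cap\ker\pi_2$ has codimension two.

(iii) The class $\xi_i(w)$ is the $H^1(T)$ component of the transform of $\mu(w)$. Suppose that $\xi_1(w)=0$, and take $v=\hbar w$. Modulo $\hbar^2$, the first dual is then a gerbe $\gamma\in H^2(X_1^\circ,\mathcal O)$ on the trivial deformation. The complex $E|_{X_1^\circ\times\{z\}}$ has a $\gamma$-twisted deformation, and taking traces gives $r\gamma=0$.

Thus $\mu(w)$ acts by zero on $K_1$, and so vanishes on $X_1^\circ$. This gives $\nu=0$. It then gives $s=0$, because $T_X$ is reflexive. Finally $c=0$, because $\bar\sigma$ is nonzero on the preimage of a general complete intersection curve in $B_1^\circ$, which is smooth and projective of dimension $n+1$. The case $i=2$ is symmetric. ∎

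### 3.4. Algebraization

**Theorem 3.6.** *Let $v$ be dualizable. Then each $\mathfrak U_i$ extends to a formal deformation $\mathcal X_i$ of $X$. Moreover $\mathcal End(\mathcal E)|_\Theta$ extends to a coherent sheaf without $\hbar$-torsion on $\mathcal X_1\times_R\mathcal X_2$.*

*Proof.* In Steps 1 and 2 we assume that $\mathcal A_v$ is a sheaf of algebras.

*Step 1: the varieties.* By (P1), the direct image $\mathcal H_i$ of $\mathcal K_i$ on $\mathfrak U_i$ is a twisted vector bundle. Choose general points $z_1,\dots,z_J\in X_2^\circ$ and lift them to $R$-points of $\mathfrak U_2$. On the large open subset $X'$ of points $y$ with all $(y,z_j)\in\Theta$, multiplication gives maps of twisted vector bundles
$$H^0(\mathcal K_{2,z_j})\otimes_R\mathcal H_1\longrightarrow\mathcal E|_{\mathfrak U_1\times z_j}.$$
After choosing bases of the free modules $H^0(\mathcal K_{2,z_j})$, these form a twisted family of representations $\rho_y$ of a quiver with one source and $J$ sinks.

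We use the following dimension count twice. In a constructible family of nondense subsets of $X_2^\circ$ with a $t$-dimensional parameter space, no member contains more than $t$ of the general points $z_j$.

First, $\rho_y$ is stable for all $y\in X'$ when $J\gg0$. Let $0\neq H'\subsetneq H^0(K_{1,y})$ generate the subsheaf $K'$. The multiplicity of a sheaf on a fibre of $f_1$ is proportional to its rank over $B_2$. By (P3), for $z$ outside a nondense subset, $H'$ therefore generates a subspace of $E_{y,z}$ of dimension $r\,e(K')/e(K_{1,y})$. By (P2),
$$\frac{e(K')}{e(K_{1,y})}-\frac{\dim H'}{h^0(K_{1,y})}$$
is bounded below by a positive constant. Only a bounded number of the $z_j$ are exceptional for $(y,H')$. Hence for $J\gg0$ the subspaces generated at the sinks have total dimension greater than $Jr\dim H'/h^0(K_{1,y})$. The whole source generates all the sinks, by (P1) and (P3). This is stability in the sense of King [Ki].

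Second, $\rho_y$ determines $y$ when $J\gg0$. Let $y\ne y'$, and identify $H^0(K_{1,y})$ with $H^0(K_{1,y'})$ in any way. The two pure sheaves are then different quotients of the same trivial bundle, so they differ at a generic point of their supports. By (P3), for general $z$ the spaces $E_{y,z}$ and $E_{y',z}$ are different quotients of $H^0(K_{1,y})\otimes H^0(K_{2,z})$. By the dimension count, this happens for some $z_j$, whatever $y$, $y'$ and the identification are.

We obtain a morphism from $\mathfrak U_1|_{X'}$ to the quasi-projective moduli space $\mathcal G_1$ of stable representations. Its reduction is algebraic and injective. The pullback of an ample class is big on $X$, hence ample. Theorem 5.1 now gives a flat projective $R$-scheme $\mathcal X_1$ extending $\mathfrak U_1|_{X'}$. By Hartogs' theorem it extends $\mathfrak U_1$. We construct $\mathcal G_2$ and $\mathcal X_2$ in the same way.

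*Step 2: the sheaf.* On a large open subset $\Theta'\subset\Theta$, the bundle $\mathcal E$ is a quotient of $\mathcal H_1\boxtimes\mathcal H_2$. So $\mathcal End(\mathcal E)$ is pulled back from a twisted Grassmann bundle over $\mathcal G_1\times\mathcal G_2$, which is quasi-projective. Hence there is a line bundle $\mathcal N$ such that $\mathcal N$ and $\mathcal N\otimes\mathcal End(\mathcal E)$ are globally generated and have algebraic reductions.

Let $\mathcal F$ be either of these two bundles, and set $M=\bigoplus_{m\ge0}H^0(\Theta',\mathcal F(m))$. The quotient $M/\hbar M$ embeds in the module of twisted sections of the reflexive extension of $\mathcal F/\hbar$ to $X\times X$. That module is finitely generated. So $M$ is finitely generated over the homogeneous coordinate ring of $\mathcal X_1\times_R\mathcal X_2$. The map $\tilde M|_{\Theta'}\to\mathcal F$ is surjective, and it is injective modulo $\hbar$. It is therefore an isomorphism.

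It follows that $\mathcal End(\mathcal E)|_{\Theta'}$ extends to a reflexive algebraic sheaf. Locally this sheaf is the kernel of a map of free modules. Its formal completion is therefore $j_*(\mathcal End(\mathcal E)|_\Theta)$, where $j$ denotes the open inclusion. Likewise the formal structure sheaf of $\mathcal X_i$ is $j_*\mathcal O_{\mathfrak U_i}$.

*Step 3: the general case.* Since $X$ is Cohen–Macaulay and smooth in codimension three, $H^2(U,\mathcal O)=\mathbb C\bar\sigma$. So we can change the component $c$ of $v$, order by order, to kill the obstructions to deforming $\mathcal O_U$ as a module. This gives $v'$ such that $\mathcal A_{v'}$ is a sheaf of algebras.

By Theorem 2.2(iii), each point of $B_i$ has a neighbourhood $O_i$ such that $\bar\sigma$ vanishes on $f_i^{-1}(O_i)$. Over this set, $\mathcal A_v$ and $\mathcal A_{v'}$ are equivalent. By Lemma 3.5(i), $v'$ is dualizable, and the $i$-th duals of $v$ and $v'$ agree over $O_i\cap B_i^\circ$.

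On $f_1^{-1}(O_1)\cap f_2^{-1}(O_2)$, the two equivalences differ by a rank one local system. Since $(f_1,f_2)$ is finite, this local system becomes trivial after shrinking the $O_i$. Thus the sheaves $j_*\mathcal O_{\mathfrak U_i}$ and $j_*(\mathcal End(\mathcal E)|_\Theta)$ for $v$ are isomorphic to those for $v'$ near every point of $X$ and of $X\times X$ respectively. They are the required extensions. ∎

### 3.5. The isometry defined by the convolution

**Proposition 3.7.**

(i) *The class $\delta$ is a nonzero multiple of the class of an isometry $g=g_{k_1,k_2}$ that is trivial on $N^\perp$.*

(ii) *Every formal arc in $\operatorname{Def}(X)$ occurs as $\mathcal X_1$ for some dualizable $v$. The period of $\mathcal X_2$ is then the image under $g$ of the period of $\mathcal X_1$.*

(iii) *Every boost of $N$ has the form $g_{k_1',k_2'}^{-1}\,g_{k_1,k_2}$.*

*Proof.* By Lemma 3.5(ii), every $w\in\mathsf W$ is the first coefficient of a dualizable $v$. By Theorem 3.6, $\xi_i$ therefore takes its values in the subspace $H^1(X,T_X)$ of $H^1(X_i^\circ,T)$. Since $\xi_i$ is injective and the dimensions agree, $\xi_i:\mathsf W\to H^1(X,T_X)$ is bijective. We can thus choose the coefficients of $v$ one at a time so that $\mathcal X_1$ is any prescribed arc.

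View $\delta$ as an endomorphism $\phi$ of $H^2(X,\mathbb Q)$. Pull back the sheaf of Theorem 3.6 to the simultaneous resolution and remove its $\hbar$-torsion. Its $\operatorname{ch}_2$ is horizontal and lies in $F^2$. Hence $\phi$ respects the Hodge filtrations of $\mathcal X_1$ and $\mathcal X_2$. To first order, this says
$$\phi\circ\xi_1(w)=\xi_2(w)\circ\phi\qquad(w\in\mathsf W).\tag{3.3}$$
The $\xi_1(w)$ and their conjugates generate $\mathfrak{so}(H^2(X,\mathbb C))$. By (3.3), this Lie algebra preserves $\ker\phi$ and the form $\phi^*q$. Since $\phi\ne0$ by Lemma 3.3, $\phi$ is a similitude. It acts on $T(X)$ by a rational scalar, and dividing by this scalar gives $g$. This proves (i) and (ii).

For (iii), take $w_0=(0,0,1)$. Cover $B_i$ by open sets $O_a$ over which $\bar\sigma$ is trivialized, with transition classes $\eta_{ab}\in H^1(f_i^{-1}(O_a\cap O_b),\mathbb C)$. Then $w_0\in\mathsf W$. The class $\xi_i(w_0)$ is represented by the vector fields whose Kodaira–Spencer classes are $\eta_{ab}\cdot\operatorname{id}_{K_i}$.

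By (3.1), on the smooth fibres these vector fields equal $k_i\,(d\phi_L)^{-1}(\eta_{ab}^{0,1})$, up to a fixed sign. Hence $\xi_i(w_0)=k_i\zeta_i$, where $\zeta_i\neq0$ is independent of $k_1$, $k_2$ and $m$. Applying (3.3) to $\sigma$ gives
$$k_1\,g_{k_1,k_2}(\zeta_1\sigma)=k_2\,\zeta_2\sigma .$$
So $g_{k_1',k_2'}^{-1}g_{k_1,k_2}\in O(N)$ has the eigenvalue $t=k_2k_1'/(k_1k_2')$ on the fixed vector $\zeta_1\sigma\ne0$. Here $t$ is an arbitrary positive rational number. An element of $O(N)$ with a positive eigenvalue $t\neq1$ is a boost, so all boosts are obtained. ∎

## 4. Algebraicity of Hodge isometries

### 4.1. Boosts

**Proposition 4.1.** *Let $N$ be a wall-free plane and let $h\in N$ be positive. Then every boost of $N$ is algebraic along $h$. So is the reflection $s_u$, for every positive $u\in N$.*

*Proof.* Fix a component of $\Omega_h$, and choose $X$ as in Section 3 with its period in this component. Let $g=g_{k_1,k_2}$. Up to sign, $h$ and $gh$ are ample on $X$. Let $S\subset\operatorname{Def}(X)$ be the locus where $h$ remains of type $(1,1)$. Over $S$ we have the smooth projective family with fibres $\tilde X_p\times\tilde X_{gp}$.

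Consider the connected components of the finite fibre powers of its relative Hilbert scheme. Their images are countably many closed analytic subsets of $S$. Choose a formal arc at the origin of $S$ that lies in none of those that are proper subsets.

Apply Proposition 3.7(ii) and Theorem 3.6 to this arc. By GAGA and Grothendieck's existence theorem, the resulting sheaf is algebraic over $R$. Its $\operatorname{ch}_2$ on the resolution specializes from a combination of $R$-flat subschemes. By the choice of the arc, these subschemes deform over all of $S$.

Hence every fibre carries a cycle whose $(2,2)$ component is $\delta$, up to products of divisors. The $(4,0)$ and $(0,4)$ components of a cycle are algebraic, and its odd components vanish here. So $g$ is algebraic on $S$, and by Lemma 2.4 on the whole component.

This holds for all $k_1,k_2$ and all positive vectors of $N$. Proposition 3.7(iii) therefore gives the assertion on boosts. Finally, $s_u$ agrees on $h^\perp$ with the boost $s_us_h$. ∎

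**Lemma 4.2.** *Proposition 4.1 holds for every split plane $N$.*

*Proof.* We first note a criterion. A split plane $P$ is wall-free if it contains a positive $x\in\Lambda$ and a primitive isotropic $\ell\in\Lambda$ with $|q(x,\ell)|>Cq(x)^2$.

To see this, let $\ell,\ell'$ be a basis of $P\cap\Lambda$ and set $\Delta=|q(\ell,\ell')|$. The $\ell'$-coordinate of $x$ divides $q(x)$, so $\Delta>Cq(x)$. If $z\in P\cap\Lambda$ has negative square, then $q(x,z)^2-q(x)q(z)=j^2\Delta^2$ for an integer $j\neq0$. Thus $q(x)|q(z)|\geq\Delta$, and $|q(z)|>C$.

It suffices to treat $s_u$, where $u\in N$ is positive and not proportional to $h$. Take $h$ and $u$ integral, and let $e\in N\cap\Lambda$ be nonzero and isotropic. Let $p_1\ne p_2$ be large primes. By weak approximation on the isotropic quadric, there is a primitive isotropic $\ell\in\Lambda$ such that
$$p_1\mid q(h,\ell)\neq0,\qquad p_2\mid q(u,\ell),\qquad p_2\nmid q(e,\ell),$$
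and such that $a=q(u,\ell)h-q(u,h)\ell$ is positive. The local conditions can be met because $h^\perp$ and $u^\perp$ are spanned by isotropic vectors, both over $\mathbb R$ and modulo large primes. At the real place, one takes $\ell$ close to an isotropic line orthogonal to $h$ but not to $u$.

Since $a\perp u$, we have $s_u=s_as_us_a$. Apply these three reflections successively, starting from $h$. The three steps take place in the planes
$$P=\langle h,\ell\rangle,\qquad s_aN,\qquad s_uP .$$
The criterion and the prime $p_1$ show that $P$ and $s_uP$ are wall-free.

The prime $p_2$ divides $q(a)$, but it divides neither $a$ nor $q(a,e)$. It therefore occurs in the denominator of $s_ae$. So the primitive vector $e'$ on the line of $s_ae$ satisfies $p_2\mid q(u,e')\ne0$, and $s_aN$ is wall-free too. Proposition 4.1 applies to each step. ∎

**Lemma 4.3.** *Let $h$ be positive. The boosts of the split planes containing $h$ generate the group of rational points of the identity component of $O(\Lambda_{\mathbb R})$.*

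*Proof.* Call this group of boosts $H$. It is normalized by $O(h^\perp)$, and it contains the boosts of the split planes through any point of $Hh$. By Meyer's theorem there is a split plane $N\ni h$. Let $\ell,\ell'$ span its isotropic lines.

Choose $h'\in Hh\setminus N$ with $q(h',\ell)\neq0$. Consider the boosts of $N$ and of $\langle h',\ell\rangle$ that double $\ell$. Their quotient is a nontrivial element of the unipotent radical $U_\ell\simeq N^\perp$ of the stabilizer of $\mathbb Q\ell$. The subgroup $H\cap U_\ell$ is stable under $O(N^\perp)$ and under $\mathbb Q_{>0}$. Hence $H\supset U_\ell$, and likewise $H\supset U_{\ell'}$.

By Eichler's theorem, these two groups generate the kernel of the spinor norm on $SO(\Lambda_{\mathbb Q})$. Boosts realize all positive spinor norms, which proves the lemma. ∎

### 4.2. The main theorem

We call an isometry *oriented* if it can be joined to a parallel transport operator by a path of real isometries.

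**Theorem 4.4.** *Let $X$ and $X'$ be deformation equivalent projective $\mathbb Q$-factorial terminal primitive symplectic varieties with $b_2\ge5$. A Hodge isometry $\psi:H^2(X,\mathbb Q)\to H^2(X',\mathbb Q)$ is algebraic in each of the following cases:*

1. *$\psi$ is oriented;*
2. *the Picard number of $X$ is at least two;*
3. *$b_2$ is even;*
4. *$X=X'$.*

*Proof.* (1) Choose markings in the same component $\mathfrak M$, and let $h$ be an ample class of $X$. By Lemma 4.3, we can write $\psi=b_1\cdots b_m$, where the $b_j$ are boosts of split planes through $h$.

Set $g_j=b_1\cdots b_j$. Then $g_{j+1}g_j^{-1}$ is a boost of a split plane through $g_jh$. By Lemma 4.2 it is algebraic along $g_jh$. Composing these isometries shows that $\psi$ is algebraic.

(2) and (3) We may compose $\psi$ with $-1$ and with reflections in classes of $NS(X)$, without affecting algebraicity. In both cases these isometries generate the group of components of $O(\Lambda_{\mathbb R})$. We conclude by (1).

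(4) The Hodge endomorphisms of $T(X)$ form a totally real or CM field. So $\psi|_{T(X)}$ either equals $\pm1$ or lies in a connected compact torus of isometries. Up to sign, its extension by the identity of $NS(X)$ is oriented. ∎

Recall that a smooth projective variety of numerical Kodaira dimension zero has a minimal model with numerically trivial canonical class. By [HP], this model has a quasi-étale cover that is a product of an abelian variety, Calabi–Yau varieties and irreducible symplectic varieties, the last two kinds possibly singular.

**Corollary 4.5.** *Let $Z$ be a smooth projective variety satisfying one of the following conditions.*

(a) *$Z$ is birational to a projective primitive symplectic variety with $b_2\geq5$.*

(b) *$Z$ has numerical Kodaira dimension zero, and the minimal crepant models of its irreducible symplectic factors have $b_2\geq5$.*

*Then for every $p$ there are a smooth projective scheme $S$ and a cycle of codimension $p$ on $S\times Z$ such that the image of $H_p(S,\mathbb C)\to H^p(Z,\mathbb C)$ contains $H^{p,0}(Z)$. Moreover, $Z$ satisfies the Lefschetz standard conjecture in degree two.*

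*Proof.* The classes lying in the image of such a map form a graded subring of cohomology. These subrings are stable under pullback and under generically finite pushforward. They contain:

- the $1$-forms, by the Poincaré bundle;
- the top degree forms, by the diagonal;
- the symplectic form on a resolution of a minimal primitive symplectic variety with $b_2\geq5$, by Theorem 4.4 applied to the identity.

These forms generate the algebra of holomorphic forms on a resolution of the product above. This proves the first assertion in case (b).

In case (a), the same three kinds of forms can be used on the product covering a minimal model $X$ of $Z$. There are no Calabi–Yau factors, since the pullback of $\sigma$ is nondegenerate. For the same reason, its restriction to a general slice gives the symplectic form of each irreducible symplectic factor. So these forms also lie in the subring, and we conclude as before.

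For $p=2$, the image is a rational Hodge substructure containing $H^{2,0}(Z)$, and the subring also contains the divisor classes. So it contains all of $H^2(Z)$. By the criterion of [C, §2], this is equivalent to the Lefschetz standard conjecture in degree two. ∎

**Remark 4.6.** A CM field is spanned by its elements of norm one. So if the endomorphism field of $T(X)$ is $\mathbb Q$ or a CM field, all Hodge classes in $H^2(\tilde X)\otimes H^2(\tilde X)$ are algebraic. Our method does not cover $b_2\le4$, and it does not give the full Lefschetz conjecture in degrees greater than two.

## 5. Appendix

We prove the extension theorem used in Section 3.4. Step 2 is the argument of Siu, Păun [Pa] and Takayama [Ta], written over the base $R$.

**Theorem 5.1.** *Let $X$ be a projective terminal variety with $K_X\sim0$. Let $X'\subset X_{\rm reg}$ be a large open subset, and let $\mathfrak U$ be a formal deformation of the complex manifold $X'$ over $R$. Suppose that there is a morphism $\mathfrak U\to\mathbb P^M$ whose reduction is algebraic, is birational onto its image, and pulls $\mathcal O(1)$ back to the restriction of an ample line bundle $L$ on $X$. Then $\mathfrak U$ is induced by a flat projective $R$-scheme with special fibre $X$.*

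*Proof.* Let $d=\dim X$, and let $\lambda$ be the pullback of $\mathcal O(1)$ to $\mathfrak U$.

*Step 1: an algebraic model.* By Hartogs' theorem, $H^0(\mathfrak U,\lambda^m)/\hbar$ embeds in $H^0(X,L^m)$. So the coordinates of $\mathbb P^M$ generate a graded $R$-domain whose Proj, say $\mathcal Y$, has relative dimension at most $d$.

The $\hbar$-adic order of sections is a valuation on the function field of $\mathcal Y$. Its centre has dimension $d$ and its residue field is $\mathbb C(X)$. It therefore comes from a divisor on the normalization of $\mathcal Y$, which has multiplicity one in the special fibre and is birational to $X$.

Let $\mathcal W\to\mathcal Y$ be a projective resolution on which this divisor $W$ is smooth. Let $H$ be the pullback of $\mathcal O(1)$, and set $\Gamma=K_{\mathcal W/R}+W-\mathcal W_0$. Then $\Gamma\le K_{\mathcal W/R}$ and $\Gamma|_W=K_W$.

A section of $a\Gamma+mH$ defines a meromorphic section of $\omega_{\mathfrak U/R}^a\otimes\lambda^m$. We claim that it is regular. This can be checked at the height one primes of the completed local rings of $\mathfrak U$. At such a prime the rational map to $\mathcal W$ is defined. It lands in the generic fibre or at the generic point of $W$, and $\mathcal W$ is smooth over $R$ at these points. The claim follows.

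Fix $m$ such that the section ring of $L^m$ is generated in degree one. On a common resolution of $W$ and $X$, the divisor $L-H$ is effective and exceptional over $X$. Since $X$ is terminal, for $a\gg0$ we have
$$H^0(W,aK_W+mH)=H^0(X,L^m).\tag{5.1}$$

*Step 2: every section $s$ in (5.1) extends to a section of $a\Gamma+mH$.* Kawamata–Viehweg vanishing holds over $R$ [Mur]. It gives the following principle.

(∗) Let $P$ be a divisor on $\mathcal W$. Suppose that, on a higher model, $P$ is $\mathbb Q$-linearly equivalent to the sum of a nef and big divisor and an effective divisor $D$ not containing $W$, with $D+W$ having simple normal crossing support. Then every section of $K_W+P$ that vanishes along $\lfloor D\rfloor$ on this model extends to a section of $\Gamma+P$.

Choose an ample divisor $A$ such that, for $0\le i<a$, the divisor $i\Gamma+A$ is very ample and all its sections on $W$ extend. For $l=ja+i$ with $0\le i<a$, set $P_l=l\Gamma+jmH+A$. We show by induction on $l$ that $s^ju$ extends to a section of $P_l$, for all $u\in H^0(W,i\Gamma+A)$. This holds for $l=0$.

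Assume it for $l$, and resolve the linear system $|P_l|$. Its moving part is nef and big. Its fixed part $D$ satisfies $D|_W\le j\operatorname{div}(s)$. Since $P_{l+1}-\Gamma$ equals $P_l$ or $P_l+mH$, the principle (∗) gives the assertion for $l+1$.

Now fix $0\neq u\in H^0(W,A)$, and let $D_j$ be the divisor of an extension of $s^ju$. Since $W$ is not contracted in $\mathcal Y$, we can write $cH\sim A+G$ with $G$ effective and not containing $W$. Then
$$(a-1)\Gamma+mH\sim_{\mathbb Q}\frac{a-1}{aj}\,(D_j+G)+\Big(\frac ma-\frac{(a-1)c}{aj}\Big)H .$$
For $j\gg0$ the last term is nef and big. The first term restricts on $W$ to the sum of $\frac{a-1}{a}\operatorname{div}(s)$ and a divisor with trivial multiplier ideal. By (∗), $s$ extends.

*Step 3: conclusion.* Set $\lambda'=\omega_{\mathfrak U/R}^a\otimes\lambda^m$ and $S=\bigoplus_jH^0(\mathfrak U,\lambda'^j)$. By Steps 1 and 2, the injection
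$$S/\hbar S\longrightarrow\bigoplus_jH^0(X,L^{mj})$$
is surjective in degree one, hence in all degrees. Thus $\operatorname{Proj}S$ is flat and projective over $R$, with special fibre $X$. The natural map from $\mathfrak U$ to its formal completion reduces to the inclusion $X'\subset X$. By flatness, it is an open immersion. ∎

## References

[A] D. Arinkin, *Autoduality of compactified Jacobians for curves with plane singularities*, J. Algebraic Geom. 22 (2013).

[ABP] D. Arinkin, J. Block, T. Pantev, *∗-quantizations of Fourier–Mukai transforms*, Geom. Funct. Anal. 23 (2013).

[BBP] O. Ben-Bassat, J. Block, T. Pantev, *Non-commutative tori and Fourier–Mukai duality*, Compos. Math. 143 (2007).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

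[BL] B. Bakker, C. Lehn, *The global moduli theory of symplectic varieties*, J. Reine Angew. Math. 790 (2022).

[BM] T. Bridgeland, A. Maciocia, *Fourier–Mukai transforms for K3 and elliptic fibrations*, J. Algebraic Geom. 11 (2002).

[Bu] N. Buskin, *Every rational Hodge isometry between two K3 surfaces is algebraic*, J. Reine Angew. Math. 755 (2019).

[C] F. Charles, *Remarks on the Lefschetz standard conjecture and hyperkähler varieties*, Comment. Math. Helv. 88 (2013).

[CM] F. Charles, E. Markman, *The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces*, Compos. Math. 149 (2013).

[DWZ] W. Donovan, C. Wang, N. Zhang, *D-equivalence conjecture for hyperkähler varieties of generalized Kummer type*, arXiv:2611.04118.

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[Fo] J. Foster, *The Lefschetz standard conjectures for IHSMs of generalized Kummer deformation type in certain degrees*, arXiv:2303.14327.

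[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.

[HP] A. Höring, T. Peternell, *Algebraic integrability of foliations with numerically trivial canonical bundle*, Invent. Math. 216 (2019).

[HS] M. Hartlieb, S. Shah, *Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations*, arXiv:2608.13403.

[Hu] D. Huybrechts, *Motives of isogenous K3 surfaces*, Comment. Math. Helv. 94 (2019).

[Ki] A. King, *Moduli of representations of finite dimensional algebras*, Quart. J. Math. 45 (1994).

[KS] M. Kashiwara, P. Schapira, *Deformation quantization modules*, Astérisque 345 (2012).

[LMP] C. Lehn, G. Mongardi, G. Pacienza, *The Morrison–Kawamata cone conjecture for singular symplectic varieties*, arXiv:2207.14754.

[Ma] E. Markman, *Rational Hodge isometries of hyper-Kähler varieties of $K3^{[n]}$-type are algebraic*, Compos. Math. 160 (2024).

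[Mat] D. Matsushita, *On base manifolds of Lagrangian fibrations*, Sci. China Math. 58 (2015).

[Mu] S. Mukai, *Semi-homogeneous vector bundles on an abelian variety*, J. Math. Kyoto Univ. 18 (1978); *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

[Mur] T. Murayama, *Relative vanishing theorems for $\mathbf Q$-schemes*, arXiv:2101.10397.

[N] Y. Namikawa, *On deformations of $\mathbb Q$-factorial symplectic varieties*, J. Reine Angew. Math. 599 (2006).

[O] OpenAI, *Numerical semiampleness of nef adjoint divisors*, preprint, October 2026, github.com/openai/math.

[Pa] M. Păun, *Siu's invariance of plurigenera: a one-tower proof*, J. Differential Geom. 76 (2007).

[Pe] F. Petit, *Fourier–Mukai transform in the quantized setting*, Adv. Math. 256 (2014).

[S] M. Schwald, *Fujiki relations and fibrations of irreducible symplectic varieties*, Épijournal Géom. Algébrique 4 (2020).

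[Ta] S. Takayama, *On the invariance and the lower semi-continuity of plurigenera of algebraic varieties*, J. Algebraic Geom. 16 (2007).

[To] Y. Toda, *Deformations and Fourier–Mukai transforms*, J. Differential Geom. 81 (2009).

[V] C. Voisin, *On the Lefschetz standard conjecture for Lagrangian covered hyper-Kähler varieties*, Adv. Math. 396 (2022).

[Y] A. Yekutieli, *Twisted deformation quantization of algebraic varieties*, Adv. Math. 268 (2015).
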